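\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Bor}{\mathsf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
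\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\SBim}{\mathbb{S}\mathbf{Bim}}
\newcommand{\bHom}{\mathbf{Hom}}
\newcommand{\bEnd}{\mathbf{End}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HHH}{HHH}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\FH}{FHilb}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title{Categorified Young symmetrizers and the flag Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the triply graded endomorphism algebra of the categorified Young symmetrizer $P_T$ for every standard tableau $T$. It is the cohomology of an affine chart of the dg flag Hilbert scheme, completed along an attracting set and tensored with an exterior algebra. This proves a conjecture of Gorsky--Negu\c{t}--Rasmussen up to completion, extending the one-column theorem of Abel--Hogancamp and the one-row theorem of Hogancamp. Without the completion the conjecture is false, already for the shape $(2,2)$. We also compute the homology of twisted projectors and of all products of partial full twists.
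\end{abstract}

\maketitle

\section{Introduction}

The Khovanov--Rozansky homology of torus links has two known kinds of stable limit. They are computed by the complexes of Soergel bimodules which categorify the one-row and the one-column Young symmetrizers \cite{Ho,AH}. Abel and Hogancamp \cite{AH} identified the endomorphism ring of the one-column projector with the ring of functions on an open subset of the flag Hilbert scheme. This is an extreme case of a conjecture of Gorsky and Rasmussen, whose precise form is \cite[Conjecture 1.9]{GNR}. The conjecture concerns the projectors $P_T$ for all standard tableaux $T$, which were constructed by Elias and Hogancamp \cite{EH}. To our knowledge only the two extreme cases have been established. In this paper we settle the conjecture for all $T$.

Fix $n\geq 2$, let $R=\C[x_1,\ldots,x_n]$ with $\deg x_i=q^2$, and let $\SBim_n$ be the category of Soergel bimodules. As in \cite{AH}, the variables $q,t,a$ record the internal, homological and Hochschild degrees, and $(k)$ raises the $q$-degree by $k$. The Rouquier complex $F(\sigma_i)$ is $B_i\to R(-1)$, with $B_i=R\otimes_{R^{s_i}}R(-1)$ in degree $0$. The complex of the full twist on the first $k$ strands is $\FT_k$. For $C,D\in\K^-(\SBim_n)$, let $\bHom(C,D)$ be the cohomology of the complex $\prod_{i,j}\Ext^\bullet_{R\otimes R}(C^i,D^j)$, the product being taken in each tridegree. Thus $\HHH(C)=\bHom(R,C)$, and the $a$-degree zero part of $\bEnd(C)$ is the ring of chain endomorphisms of $C$ up to homotopy.

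We now recall the geometric side. Let $V=\C^n$, let $\Bor\subset GL(V)$ be the lower triangular subgroup, and let $\fn\subset\fb$ be the strictly lower triangular and the lower triangular matrices. The \emph{free flag Hilbert scheme} is the smooth variety
\[
\cN=\{(X,Y,v)\in\fb\times\fn\times V:\ \C\langle X,Y\rangle v=V\}/\Bor .
\]
The entries of $X,Y,v$ have degrees $q^2$, $q^{-2}t^2$, $1$. The $\Bor$-equivariant quotients $V_k$ of $V$, of dimension $k$, define vector bundles on $\cN$. The commutator $[X,Y]$ is a section of the bundle associated to $\fn$. Its zero scheme $\FH$ parametrizes flags of ideals $I_1\supset\cdots\supset I_n$ in $\C[x,y]$ of colengths $1,\ldots,n$, supported on the line $y=0$. Its Koszul complex is the structure sheaf of the \emph{dg flag Hilbert scheme} $\FH^{\rm dg}$ of \cite{GNR}. Cohomological degrees are absorbed in $t$, so a Koszul generator has $t^{-1}$ times the degree of its equation.

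\begin{definition}
Let $T$ be a standard tableau with $n$ boxes. If the box labelled $k$ lies in row $i$ and column $j$, counted from $0$, set $m_k=X^iY^j$. Let $\cN_T\subset\cN$ be the affine open set on which $m_1v,\ldots,m_kv$ is a basis of $V_k$ for every $k$. Put $\FH_T=\FH\cap\cN_T$, and let $\cA_T$ be the Koszul dg algebra of $[X,Y]$ on $\cN_T$.

Let $\fa_T\subset\C[\FH_T]$ be the ideal generated by the homogeneous functions of positive $t$-degree. For a graded $\C[\FH_T]$-module $H$, put $H^\wedge=\varprojlim H/\fa_T^rH$, the limit being taken in each degree.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm-main}
For every standard tableau $T$ there is an isomorphism of triply graded algebras
\[
\bEnd(P_T)\cong H^\bullet(\cA_T)^\wedge\otimes\Lambda[\xi_1,\ldots,\xi_n],\qquad \deg\xi_k=aq^{-2}(\deg m_k)^{-1}.
\]
\end{theorem}

Conjecture 1.9 of \cite{GNR} is this statement without the completion. If $T$ has one column or one row, then the $t$-degrees in $\C[\FH_T]$ all have the same sign, so the completion changes nothing and we recover the theorems of \cite{AH,Ho}. In general it cannot be omitted.

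\begin{corollary}\label{cor-false}
If $T$ has shape $(2,2)$, then the tridegree zero part of $\bEnd(P_T)$ has uncountable dimension. In particular $\bEnd(P_T)$ is not isomorphic to $H^\bullet(\cA_T)\otimes\Lambda[\xi_1,\ldots,\xi_4]$, even as a vector space.
\end{corollary}

The main theorem of \cite{AH} also covers the one-column projector twisted by a permutation. This too has a counterpart for all $T$. For $J\subset\{1,\ldots,n-1\}$, let $\sigma_J$ be the product of the $\sigma_i$ with $i\in J$, in increasing order. Every cycle type is represented by such a braid. On the locus where $X_{ii}=X_{i+1,i+1}$ for all $i\in J$, the commutator takes values in
\[
\fn_J=\{A\in\fn:\ A_{i+1,i}=0\text{ for }i\in J\}.
\]
Let $\cA_{T,J}$ be the Koszul complex of this section of $\fn_J$, on the part of the locus which lies in $\cN_T$.

\begin{theorem}\label{thm-twisted}
For all $T$ and $J$ there is an isomorphism of triply graded vector spaces
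\[
\bHom(P_T,F(\sigma_J)\otimes P_T)\cong (q^{-1}t)^{|J|}\,H^\bullet(\cA_{T,J})^\wedge\otimes\Lambda[\xi_1,\ldots,\xi_n].
\]
\end{theorem}

The same method applies before passing to a limit. Let $\Lambda$ be the exterior algebra of the bundle $V^\vee$, with $V^\vee$ shifted by $aq^{-2}$. The next statement is \cite[Corollary 1.3]{GNR}, where it is conditional.

\begin{theorem}\label{thm-twists}
For all integers $r_1,\ldots,r_n$ there is an isomorphism of triply graded vector spaces
\[
\HHH\Big(\bigotimes_k\FT_k^{\otimes r_k}\Big)\cong H^\bullet\Big(\FH^{\rm dg},\ \bigotimes_k(\det V_k)^{\otimes r_k}\otimes\Lambda\Big).
\]
\end{theorem}

\begin{remark}
In \cite[Conjecture 1.1]{GNR} such formulas are explained by a fully faithful monoidal functor from sheaves on $\FH^{\rm dg}$ to $\K^b(\SBim_n)$, sending $\det V_k$ to $\FT_k$. We show in Proposition \ref{prop-nomonoidal} that such a functor cannot be monoidal. Our functor goes in the opposite direction, into matrix factorizations. Accordingly, Theorem \ref{thm-main} is a statement about cohomology algebras, and we do not claim a quasi-isomorphism of dg algebras.
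\end{remark}

\subsection{A comparison with earlier work}
The category of matrix factorizations that we use is a version of the one introduced by Oblomkov and Rozansky \cite{OR1}. In \cite{OR3} they compare it with Soergel bimodules, and Theorem \ref{thm-embed} below is a form of their comparison theorem. We need it for unbounded complexes, together with the right action of braids, so we give a separate proof. In \cite{OR2} they express their homology of Coxeter links by Koszul complexes on $\cN$. Theorem \ref{thm-twists} is close to what one obtains by combining \cite{OR2} and \cite{OR3}, and $\cA_{T,J}$ is a local version of those complexes.

The idea that $P_T$ should be a localization at a torus fixed point appears in \cite{GNR}, and as an expectation in \cite{OR3}. The new steps here are the identification of $P_T$ with a local cohomology object (Theorem \ref{thm-loc}) and the computation of the product on a chart (Proposition \ref{prop-ring}).

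Several techniques are borrowed. The orthogonality of standard and costandard objects is modelled on \cite{LW}. The relation between Hochschild degree and Jucys--Murphy braids appears in \cite{BT,GHMN}. The argument in \S\ref{sec-vanishing} is a weight estimate in the style of \cite{HL} for the Markov move of \cite{OR1}.

\subsection{Outline of the paper}
In \S\ref{sec-model} we embed $\K^-(\SBim_n)$ in a category of matrix factorizations. In \S\ref{sec-loc} we find the image of $P_T$. In \S\ref{sec-comp} we prove the results stated above. One vanishing statement used in \S\ref{sec-model} is postponed to \S\ref{sec-vanishing}, which does not depend on the results derived from it.

\section{A geometric model for Soergel bimodules}\label{sec-model}

In this section we construct a functor $\Phi$ which turns the partial full twists into line bundles. All sheaves are graded and equivariant for $G=GL(V)$, and all functors are derived.

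\subsection{Kernels on the Steinberg variety}
Let $\Fl$ be the variety of flags $V=F^0\supset\cdots\supset F^n=0$. Put $V_k=V/F^k$ and $\cL_k=F^{k-1}/F^k$. Let $\g=\mathfrak{gl}(V)$, let $\tg$ be the variety of pairs $(X,F)$ such that $X$ preserves $F$, and let $x_k$ be the eigenvalue of $X$ on $\cL_k$. Forgetting $F^i$ defines a map $\pi_i:\tg\to\tg_i$.

The Steinberg variety $\St=\tg\times_\g\tg$ is a complete intersection in $\tg\times\tg$. Primes will refer to the second factor. Let $\cH$ be its bounded derived category of coherent sheaves. It is monoidal under convolution, which we write as juxtaposition. The unit $\one$ is the structure sheaf of the diagonal, and we regard $\cL_k$ as a sheaf on the diagonal.

The variety $\St_i=\tg\times_{\tg_i}\tg$ is the union of the diagonal and the smooth variety $Z_i$ defined by $(X-x_i)F'^i\subset F^{i+1}$. They meet along the divisor $D_i=\{F^i=F'^i\}$ of $Z_i$, which is the divisor $x_i=x_{i+1}$ of the diagonal. Put
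\[
B_i=\cO_{\St_i}(-1),\qquad \nabla_i=\cO_{Z_i}(-1),\qquad \Delta_i=\cO_{Z_i}(-D_i)(-1).
\]
Convolution with $B_i$ is $\pi_i^*\pi_{i*}(-1)$, and there are short exact sequences
\begin{equation}\label{eq-ses}
\one(1)\to B_i\to\nabla_i,\qquad\qquad \Delta_i\to B_i\to\one(-1).
\end{equation}
We use the following result of Bezrukavnikov and Riche \cite[\S\S1.5, 1.6, 2]{BR}: \emph{the objects $\Delta_i$ and $\nabla_i$ are mutually inverse, and the product of the $\nabla_i$ along a reduced word for $w\in S_n$ is a sheaf $\nabla_w$ which depends only on $w$.} It is stated there for $SL_n$, which is equivalent, and for kernels on $\tg\times\tg$. Since the products in question are sheaves, the isomorphisms hold on $\St$.

Thus $\sigma_i\mapsto\Delta_i$ assigns an object $\Delta(\beta)$ to each braid $\beta$. We write $\Delta_w$ for the positive lift of $w$, so that $\Delta_w^{-1}=\nabla_{w^{-1}}$. Since $\cO(-D_i)=\cL_i^{-1}\otimes\cL'_{i+1}$, we have $\Delta_i\cong\cL_i^{-1}\nabla_i\cL_{i+1}$, and hence
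\begin{equation}\label{eq-bernstein}
\Delta_i\cL_i\Delta_i\cong\cL_{i+1}.
\end{equation}

\subsection{Matrix factorizations}
Let $\cY$ be a smooth quasi-projective $G$-variety, graded by $q$ and by even powers of $t$, and let $W$ be an invariant function of degree $t^2$. Write $\MF(\cY,W)$ for the dg derived category of equivariant quasi-coherent factorizations of $W$ with differential of degree $t$; see \cite{BFK}. The coherent factorizations are compact generators. Every object is supported on the critical locus of $W$, so shrinking $\cY$ to a neighborhood of that locus does not change the category. We write $\Hom^*$ for the sum of the morphism spaces of all bidegrees. We use Kn\"orrer periodicity in the following form.

\begin{theorem}[\cite{Is,Hi}]\label{thm-knorrer}
Let $s$ be a regular invariant section of a vector bundle $\cE$ on $\cY$, with zero scheme $\cY_0$. Grade the total space of $\cE^\vee$ so that the function $\langle s,-\rangle$ has degree $t^2$. Let $i$ be the inclusion of $\cE^\vee|_{\cY_0}$ in this total space, and let $p$ be its projection to $\cY_0$.
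\begin{enumerate}
\item If the $t$-grading on $\cY$ is trivial, then $i_*p^*$ identifies $D^b\mathrm{Coh}(\cY_0)$ with the coherent factorizations of $\langle s,-\rangle$.
\item If $W|_{\cY_0}$ is flat, then $i_*p^*:\MF(\cY_0,W)\to\MF(\cE^\vee,W+\langle s,-\rangle)$ is an equivalence.
\end{enumerate}
\end{theorem}

Let $\cZ=\tg\times\g\times V$, with points $(X,F,Y,v)$, and put
\[
\cX=\cZ\times_{\g\times V}\cZ,\qquad W=\Tr\big(Y(X-X')\big).
\]
At a critical point of $W$ we have $X=X'$ and $[X,Y]=0$, and $Y$ acts by zero on every $\cL_k$ and $\cL'_k$. Call a point \emph{stable} if $\C\langle X,Y\rangle v=V$, and set $\cC=\MF(\cX^{\rm st},W)$.

By Theorem \ref{thm-knorrer}(1), $\MF(\cX,W)$ is the ind-completion of $D^b\mathrm{Coh}(\St\times V)$, so $\cH$ acts on it by right convolution. An object $M\in\cH$ gives the factorization $M\otimes\C[Y,v]$. We denote its restriction to $\cX^{\rm st}$ by $M$ again. Let $\mathsf{j}_k=\sigma_{k-1}\cdots\sigma_1\sigma_1\cdots\sigma_{k-1}$ be the Jucys--Murphy braid.

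\begin{lemma}\label{lem-action}
Right convolution with $B_i,\Delta_i,\nabla_i,\cL_k$ descends to $\cC$. For $M\in\cC$ we have $M\Delta(\mathsf{j}_k)\cong M\otimes\cL'_k$.
\end{lemma}
\begin{proof}
By base change, $B_i$ acts on factorizations by $\pi_i^*\pi_{i*}(-1)$, applied to $(X',F')$. Stability depends only on $(X,Y,v)$, so this functor preserves the objects supported on the unstable locus. By \eqref{eq-ses} so do $\Delta_i$ and $\nabla_i$, and $\cL_k$ acts by tensoring with $\cL'_k$.

At a stable critical point $X$ and $Y$ preserve $F'^1$, so $v\notin F'^1$. Hence $v$ trivializes $\cL'_1$ near the critical locus, and $\cL_1$ acts on $\cC$ as the identity. Now apply \eqref{eq-bernstein}.
\end{proof}

\subsection{Standard and costandard objects}
From now on, morphisms between objects of $\cH$ are taken in $\cC$. The following is proved in \S\ref{sec-vanishing}.

\begin{proposition}\label{prop-vanish}
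We have $\Hom^*(\one,\one)=R$, in $t$-degree $0$, and $\Hom^*(\one,\nabla_w)=0$ for $w\neq1$.
\end{proposition}

\begin{corollary}\label{cor-orth}
The space $\Hom^*(\Delta_x,\nabla_y)$ is zero for $x\neq y$, and lies in $t$-degree $0$ for $x=y$.
\end{corollary}
\begin{proof}
Use induction on the length of $x$. Let $x=us_i>u$, so that the space is $\Hom^*(\Delta_u,\nabla_y\nabla_i)$. If $ys_i>y$, then $\nabla_y\nabla_i=\nabla_{ys_i}$ with $ys_i\neq u$, so the space is zero. If $ys_i<y$, then $y\neq u$ and $\Hom^*(\Delta_u,\nabla_y)=0$. The sequences \eqref{eq-ses} then give
\[
\Hom^*(\Delta_u,\nabla_y\nabla_i)\cong\Hom^*(\Delta_u,\nabla_yB_i)\cong\Hom^*(\Delta_u,\nabla_y\Delta_i)=\Hom^*(\Delta_u,\nabla_{ys_i}).\qedhere
\]
\end{proof}

A \emph{Bott--Samelson object} is a $q$-shift of a product of the $B_i$.

\begin{proposition}\label{prop-pure}
If $B,B'$ are Bott--Samelson objects, then $\Hom^*(B',B\otimes\Lambda^kV^\vee)$ lies in $t$-degree $0$ for every $k$.
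\end{proposition}
\begin{proof}
By \eqref{eq-ses}, $B_i\nabla_y$ is an extension of $q$-shifts of $\nabla_y$ and $\nabla_{s_iy}$: use the first sequence if $s_iy>y$ and the second otherwise. So $B\nabla_x$ is an iterated extension of $q$-shifts of the $\nabla_y$, for every $x$. Likewise $B'\Delta_x$ is an iterated extension of $q$-shifts of the $\Delta_y$.

For $I\subset\{1,\ldots,n\}$, the braid $\mathsf{j}_I=\prod_{i\in I}\mathsf{j}_i$ has the form $\beta\beta^{\rm rev}$, where $\beta$ is the positive lift of a permutation $x$ and $\beta^{\rm rev}$ is the reversed word. To see this, let $m=\max I$, let $c=\sigma_{m-1}\cdots\sigma_1$, and write $\mathsf{j}_{I\setminus m}=\beta_0\beta_0^{\rm rev}$ with $\beta_0$ a reduced word on $m-1$ strands. For a braid $\gamma$ on $m-1$ strands we have $\gamma c=c\gamma^+$, where $+$ raises all indices by one. So $\mathsf{j}_I=\beta_0\beta_0^{\rm rev}cc^{\rm rev}=(c\beta_0^+)(c\beta_0^+)^{\rm rev}$, and $c\beta_0^+=\beta_0c$ is reduced.

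The bundle $\Lambda^kV$ is filtered by the line bundles $\bigotimes_{i\in I}\cL'_i$ with $|I|=k$. By Lemma \ref{lem-action} it therefore suffices to consider
\[
\Hom^*(B'\Delta_x\Delta_{x^{-1}},B)=\Hom^*(B'\Delta_x,B\nabla_x).
\]
This lies in $t$-degree $0$ by Corollary \ref{cor-orth}.
\end{proof}

\subsection{The embedding}
For $M,N\in\cC$ put $\bHom(M,N)=\Hom^*(M,N\otimes\Lambda)$. Composition uses the product of $\Lambda$.

\begin{theorem}\label{thm-embed}
There is an exact functor $\Phi:\K^-(\SBim_n)\to\cC$ with the following properties.
\begin{enumerate}
\item $\Phi(R)=\one$, and $\Phi(C)$ is the homotopy colimit of the coherent factorizations $\Phi(C^{\geq -m})$.
\item $\bHom(C,D)\cong\bHom(\Phi C,\Phi D)$, compatibly with composition.
\item $\Phi(C\otimes F(\beta))\cong\Phi(C)\Delta(\beta)$. In particular $\Phi(C\otimes\FT_k)\cong\Phi(C)\otimes\det V'_k$.
\end{enumerate}
\end{theorem}
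\begin{proof}
Consider the open set where $v$ is a cyclic vector for $X$. There the quotients of $\g\times V$, $\tg_i\times V$ and $\tg\times V$ by $G$ are the spectra of $R^{S_n}$, $R^{s_i}$ and $R$. Restriction to this set is thus a monoidal functor $M\mapsto M^{\rm cyc}$ from $\cH$ to complexes of $R\otimes_{R^{S_n}}R$-modules. It sends $B_i$ to the bimodule $B_i$, and $B_i\to\one(-1)$ to the multiplication map.

The section $Yv$ of $V$ is regular on $\cX^{\rm st}$, because $v\neq0$ there. Let $i:\cX_0\to\cX^{\rm st}$ be its zero locus, and let $\mathrm{Kos}\simeq i_*\cO$ be its Koszul algebra. Then
\begin{equation}\label{eq-kos}
\Hom^*(M,N\otimes\mathrm{Kos})\cong\Hom^*(i^*M,i^*N),
\end{equation}
compatibly with composition. On the support of $i^*M$ we have $[X,Y]=0$ and $Yv=0$, so $v$ is cyclic for $X$. We may therefore restrict to the part of $\cX_0$ where $v$ is cyclic for $X$.

On that part, Theorem \ref{thm-knorrer}(1) applies to the section $X-X'$ of $\Hom(V,V/\C v)$. Its zero scheme consists of the points with $X'\in X+v\otimes V^\vee$. Every such $X'$ has $v$ as a cyclic vector, and the characteristic polynomial identifies this affine space of matrices with $\Spec R^{S_n}$. So the zero scheme has the expected dimension, and its quotient by $G$ is $\Spec R\otimes R$. For $M\in\cH$, the factorization $i^*M$ corresponds to $M^{\rm cyc}$, regarded as a complex of bimodules. For Bott--Samelson objects $M,N$, the right side of \eqref{eq-kos} is therefore $\Ext^\bullet_{R\otimes R}(M^{\rm cyc},N^{\rm cyc})$.

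The algebra $\mathrm{Kos}$ has a multiplicative filtration with subquotients $(q^{-2}t)^k\Lambda^kV^\vee$. By Proposition \ref{prop-pure}, the $k$-th subquotient contributes to the left side of \eqref{eq-kos} only in $t$-degree $k$. We conclude that
\begin{equation}\label{eq-ext}
\bHom(M,N)\cong\Ext^\bullet_{R\otimes R}(M^{\rm cyc},N^{\rm cyc})
\end{equation}
for Bott--Samelson objects, compatibly with composition. In $a$-degree zero this isomorphism is restriction to the cyclic locus.

The complexes computing the left side of \eqref{eq-ext} have cohomology only in $t$-degree $0$. By truncation, the dg category they form is quasi-equivalent to the category of Bott--Samelson bimodules with morphisms $\Ext^\bullet$, and similarly in $a$-degree zero. Now $\K^-(\SBim_n)$ is a full subcategory of the derived category of modules over the category of Bott--Samelson bimodules. We obtain $\Phi$ by extending along colimits. Since Bott--Samelson objects are compact, (1) and (2) follow.

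The functors $C\mapsto\Phi(C\otimes B_i)$ and $C\mapsto\Phi(C)B_i$, together with their maps to $\Phi(C)(-1)$, are determined by their restrictions to Bott--Samelson bimodules. There they take values in Bott--Samelson objects, whose morphism complexes have cohomology only in degree $0$. So it is enough to identify them on cohomology, which we do by restricting to the cyclic locus. Taking fibers of the two maps gives (3) for $\beta=\sigma_i$, hence for all $\beta$. The last assertion follows from Lemma \ref{lem-action}, since the full twist on $k$ strands is $\mathsf{j}_1\cdots\mathsf{j}_k$.
\end{proof}

\section{The projectors as local cohomology}\label{sec-loc}

In this section we determine $\Phi(P_T)$. Let $c_k(T)$ be the sum of the column numbers of the first $k$ boxes of $T$. The sequence $c_1(T),\ldots,c_n(T)$ determines $T$. We need only the following properties of the complexes $P_T\in\K^-(\SBim_n)$, which are part of the main theorem of Elias and Hogancamp \cite[\S1.5]{EH}.
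\begin{enumerate}
\item[(P1)] $R$ is homotopy equivalent to an iterated extension of the $P_T$, each occurring once.
\item[(P2)] $P_T\otimes\FT_k$ is homotopy equivalent to $P_T$ shifted by $t^{2c_k(T)}$ and a power of $q$.
\end{enumerate}

\subsection{A stratification}
For a point of $\FH$, put $Q_k=\C[x,y]/I_k$. The dimensions of the spaces $y^jQ_k/y^{j+1}Q_k$ are the column lengths of a Young diagram of size $k$. These diagrams increase with $k$, so they form a standard tableau. Let $\Sigma_T$ be the set of points with tableau $T$.

\begin{lemma}\label{lem-strata}
The set $\Sigma_T$ is the zero set of $\fa_T$ in $\FH_T$. The tableaux can be ordered so that the union of the $\Sigma_T$ over any initial segment is closed.
\end{lemma}
\begin{proof}
The $\C[x]$-module $y^jQ_k/y^{j+1}Q_k$ is generated by $y^j$, so it has a basis $y^j,xy^j,x^2y^j,\ldots$ of the appropriate length. Hence $\Sigma_T\subset\FH_T$.

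The ring $\C[\FH_T]$ is generated by the coefficients in the expansions of monomials modulo $I_k$ in the basis $m_1,\ldots,m_k$. The coefficient of $m_l$ in $m$ has degree $\deg m/\deg m_l$. So $\fa_T$ vanishes at a point exactly when, for all $j$ and $k$, the space $y^jQ_k$ is spanned by those $m_l$ with $l\leq k$ which are divisible by $y^j$. This is the condition defining $\Sigma_T$.

The function $\sum_{j\geq1}\dim y^jQ_k$ is lower semicontinuous, and it equals $c_k(T)$ on $\Sigma_T$. We may therefore order the tableaux by $\sum_kc_k(T)$, breaking ties arbitrarily.
\end{proof}

Let $U_T\subset\cZ$ be the open set where $m_1v,\ldots,m_kv$ is a basis of $V_k$ for every $k$. It is affine, being the non-vanishing locus of a section of the ample bundle $\bigotimes_k\det V_k$. Projecting $m_kv$ to $F^{k-1}$ along the span of the previous vectors gives a basis of $V$ adapted to $F$. So $G$ acts freely on $U_T$, and all bundles associated to representations of $\Bor$ have homogeneous bases there. In particular $\det V_k$ has a generator of $t$-degree $2c_k(T)$.

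The ring $A_T=\C[U_T]^G$ is smooth and surjects onto $\C[\FH_T]$. Choose homogeneous generators of $A_T$, and let $f_1,\ldots,f_r$ be those of positive $t$-degree. Their images generate $\fa_T$.

Let $j:\cX_T\to\cX^{\rm st}$ be the open set where $(X',F',Y,v)\in U_T$. The functions $f_i$ act on it through these coordinates. Let $\check K$ be the stable Koszul complex $\bigotimes_i(\cO\to\cO[f_i^{-1}])$, and define
\[
\Gamma_T(M)=j_*(\check K\otimes j^*M).
\]
The stable critical locus maps to $\FH$ by $(X',F',Y,v)$, and $\Gamma_T$ is the functor of local cohomology along the preimage of $\Sigma_T$. By Lemma \ref{lem-strata} and the usual triangles for local cohomology, every $M\in\cC$ is an iterated extension of the objects $\Gamma_T(M)$, each occurring once.

\subsection{Identifying the projectors}

\begin{lemma}\label{lem-complete}
Let $E,M$ be coherent factorizations on $\cX_T$.
\begin{enumerate}
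\item $H=\Hom^*(E,M)$ is a finitely generated $A_T$-module.
\item The $t$-degrees in $\Hom^*(E,\check K\otimes M)$ are bounded above.
\item $\Hom^*(\check K\otimes E,\check K\otimes M)$ is the degreewise completion of $H$ at $(f_1,\ldots,f_r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cohomology sheaves of the sheaf Hom complex are coherent and supported on the critical locus, which is proper over $U_T$. This gives (1).

For (2), it suffices to show that the local cohomology modules $H^p_{(f)}(H)$ are bounded above. Write $A_T$ as a quotient of a polynomial ring $\C[f,g]$, where the variables $g$ have $t$-degree at most $0$. Then $H$ has a finite graded free resolution over $\C[f,g]$. The local cohomology of $\C[f,g]$ is spanned by monomials with negative exponents in the $f_i$, so it is bounded above.

The space in (3) equals $\Hom^*(\check K\otimes E,M)$. It is computed by the homotopy limit over $m$ of the Hom complex from $E$ to $M$, tensored with the Koszul complex of $f_1^m,\ldots,f_r^m$. Since $A_T$ is Noetherian and $H$ is finitely generated, the higher Koszul homologies of $H$ form pro-zero systems. So the limit is $\varprojlim H/(f_1^m,\ldots,f_r^m)H$.
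\end{proof}

\begin{theorem}\label{thm-loc}
For every $C\in\K^b(\SBim_n)$ we have $\Phi(C\otimes P_T)\cong\Gamma_T\Phi(C)$.
\end{theorem}
\begin{proof}
Put $M_T=\Phi(C\otimes P_T)$. We claim that $\Gamma_S(M_T)=0$ for $S\neq T$. Let $E$ be a coherent factorization on $\cX_S$, and consider
\[
H=\Hom^*(E,\Gamma_S(M_T)|_{\cX_S}).
\]

The complex $C\otimes P_T$ is bounded above. Its terms are sums of $q$-shifts of finitely many indecomposable bimodules. By Lemma \ref{lem-complete}(2) and Theorem \ref{thm-embed}(1), the $t$-degrees in $H$ are bounded above.

Choose $k$ with $c_k(S)\neq c_k(T)$. By (P2) and Theorem \ref{thm-embed}(3), tensoring with $\det V'_k$ shifts $M_T$ by $t^{2c_k(T)}$ and a power of $q$. On $\cX_S$ this line bundle is trivial, with a generator of $t$-degree $2c_k(S)$. So $H$ is isomorphic to a shift of itself by a nonzero power of $t$ and some power of $q$. Being bounded above, it is zero. The objects $E$ generate, so the claim follows.

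Since $M_T$ is an iterated extension of the $\Gamma_S(M_T)$, the claim gives $M_T\cong\Gamma_T(M_T)$. By (P1), $\Phi(C)$ is an iterated extension of the $M_S$, so the claim also gives $\Gamma_T\Phi(C)\cong\Gamma_T(M_T)$.
\end{proof}

\section{Computations of homology}\label{sec-comp}

In this section we compute morphisms out of $\one$, which is the structure sheaf of the diagonal $\delta:\cZ\to\cX$.

Let $\cI$ be the ideal of the diagonal. Its conormal bundle $\Omega=\cI/\cI^2$ is the cotangent bundle of $\tg$, pulled back to $\cZ$. Let $\omega\in\Omega$ be the class of $W$. Up to sign it is the differential of $\Tr(XY)$, with $Y$ held fixed. On $\cZ/G=(\fb\times\g\times V)/\Bor$ there is an exact sequence
\begin{equation}\label{eq-omega}
0\to\fn\to\Omega\to\fb^\vee\to0 .
\end{equation}
The image of $\omega$ in $\fb^\vee=\g/\fn$ is $\pm Y$, which is a regular section. On its zero locus $\omega$ is the section $\pm[X,Y]$ of $\fn$. So on the stable locus the Koszul algebra of $\omega$ is quasi-isomorphic to the structure sheaf of $\FH^{\rm dg}$, and on $U_T$ it is quasi-isomorphic to $\cA_T$.

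\subsection{The flag Hilbert scheme and $\bEnd(P_T)$}
The endomorphisms of a Koszul factorization form in general a Clifford algebra; see \cite{Dy}. On our charts a symmetry removes the quadratic term.

\begin{proposition}\label{prop-ring}
There is an isomorphism of $A_T$-algebras $\End^*(\one|_{\cX_T})\cong H^\bullet(\cA_T)$.
\end{proposition}
\begin{proof}
The affine variety $U_T\times_{\g\times V}U_T$ is a neighborhood of the diagonal, with a free action of $G$. Since $\one$ is supported on the diagonal, we may work over the graded $\cI$-adic completion $O$ of its ring of invariants.

Let $\tau$ be the involution exchanging the two factors. It acts trivially on $O/\cI=A_T$ and by $-1$ on $\Omega$, and $\tau(W)=-W$. By smoothness and averaging, there is a graded splitting $A_T\to O$ with $\tau$-invariant image. Choose homogeneous $z_1,\ldots,z_m\in\cI$ with $\tau(z_b)=-z_b$ which lift a basis of $\Omega$. Then $O=A_T[[z]]$ in the graded sense, and $W$ is an odd function of $z$. So we can write
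\[
W=\sum_bz_bw_b,\qquad w_b=\omega_b+\sum_cw_{bc}z_c,\qquad w_{bc}\in\cI,
\]
where the $\omega_b\in A_T$ are the components of $\omega$.

The object $\one$ is represented by the Koszul factorization
\[
K=O\otimes\Lambda[\eta_1,\ldots,\eta_m],\qquad d=\sum_b(z_b\partial_b+w_b\eta_b),\qquad\partial_b=\partial/\partial\eta_b .
\]
The augmentation $\varepsilon:K\to A_T$ is an equivalence, so composing with it is a quasi-isomorphism $\End_O(K)\to\Hom_O(K,A_T)$. We have $[d,\eta_b]=z_b$ and $[d,\partial_b]=w_b$. Hence the operators $\theta_b=\partial_b-\sum_cw_{bc}\eta_c$ satisfy $[d,\theta_b]=\omega_b$.

Let $L$ be the Koszul algebra of $\omega_1,\ldots,\omega_m$ over $A_T$. Define $\rho:L\to\End_O(K)$ by sending a product of generators to the antisymmetrized product of the corresponding $\theta_b$. This is a chain map, because the $\omega_b$ are central. The composite $\varepsilon\rho:L\to\Hom_O(K,A_T)$ is an isomorphism, so $\rho$ is a quasi-isomorphism.

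Modulo $\cI$ we have $\theta_b=\partial_b$, and these operators anticommute. Therefore $\varepsilon\rho(u)\rho(u')=\varepsilon\rho(uu')$ for all $u,u'\in L$, and $\rho$ is multiplicative on cohomology. Finally, $\cI$ acts by zero on cohomology since $z_b=[d,\eta_b]$. So the action of $A_T$ does not depend on the splitting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorems \ref{thm-embed} and \ref{thm-loc}, $\bEnd(P_T)\cong\bEnd(\Gamma_T\one)$, and this can be computed on $\cX_T$. There $V$ has the basis $m_kv$. So $\Lambda$ is the exterior algebra on the dual basis $\xi_1,\ldots,\xi_n$, whose degrees are as stated, and
\[
\bEnd(P_T)\cong\End^*(\check K\otimes\one|_{\cX_T})\otimes\Lambda[\xi_1,\ldots,\xi_n].
\]
By Lemma \ref{lem-complete}(3) and Proposition \ref{prop-ring}, the first factor is $H^\bullet(\cA_T)^\wedge$, and the completion map is the ring homomorphism induced by $\check K\otimes-$. The product is $A_T$-bilinear. So it is determined modulo each power of $\fa_T$ by the product of $H^\bullet(\cA_T)$.
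\end{proof}

\subsection{The cases $n=3$ and $n=4$}

\begin{example}
Let $n=3$ and $(m_1,m_2,m_3)=(1,X,Y)$. On $\cN_T$ we can normalize $v=e_1$, $X_{21}=Y_{31}=1$ and $X_{31}=0$. One entry of $[X,Y]$ eliminates $Y_{32}$, and the other two form a regular sequence. Put $u=Y_{21}$ and $w=X_{32}$, of degrees $q^{-4}t^2$ and $q^6t^{-2}$. Each bidegree contains only finitely many monomials, so the completion is trivial and
\[
\bEnd(P_T)\cong\frac{\C[x_1,x_2,x_3,u,w]}{\big((x_1-x_2)u,\ (x_2-x_3)(x_3-x_1+uw)\big)}\otimes\Lambda[\xi_1,\xi_2,\xi_3].
\]
\end{example}

\begin{proof}[Proof of Corollary \ref{cor-false}]
The monomials of $T$ are $1,X,Y,XY$ or $1,Y,X,XY$. Put $\mathfrak{m}=(x,y)$ and consider the flags
\[
I_1=\mathfrak{m},\qquad I_2,\qquad I_3=\mathfrak{m}^2,\qquad I_4=\mathfrak{m}^3+(x^2-bxy,\ y^2-cxy),
\]
where $I_2$ is $(x^2,y)$ in the first case and $(x,y^2)$ in the second. They lie in $\FH_T$ for all $b,c\in\C$. Restriction to this family is a graded surjection $\C[\FH_T]\to\C[b,c]$, with $\deg b=q^4t^{-2}$ and $\deg c=q^{-4}t^2$. It maps $\fa_T$ onto $(c)$. So the degree zero part of $\C[\FH_T]^\wedge$ surjects onto $\C[[bc]]$, which has uncountable dimension. Now $\C[\FH_T]$ is a direct summand of $H^\bullet(\cA_T)$, while $\cA_T$ has countable dimension.
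\end{proof}

\subsection{Homology of twisted projectors}

\begin{proof}[Proof of Theorem \ref{thm-twisted}]
As above, it suffices to compute $\Hom^*(\one,\Delta(\sigma_J))$ on $\cX_T$. Put $r=|J|$.

Let $Z_J$ be the iterated fiber product over $\tg$ of the $Z_i$ with $i\in J$. It embeds in $\St$, since the intermediate flags are determined by the outer ones. The pairs $(F,F')$ which occur form an iterated $\mathbb{P}^1$-bundle over $\Fl$. In it the diagonal is the transverse intersection of the divisors $D_i=\{F^i=F'^i\}$, $i\in J$.

Over this base, $Z_J$ is cut out of the bundle of matrices preserving $F$ by $r$ successive linear equations. Over the diagonal these are the independent equations $x_i=x_{i+1}$. Every nonempty closed $G$-stable subset of $\Fl\times\Fl$ contains the diagonal, so the equations are independent everywhere. Thus $Z_J$ is smooth, the fiber products are transverse, and
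\[
\Delta(\sigma_J)=\cO_{Z_J}\Big(-\sum_{i\in J}D_i\Big)(-r).
\]
Moreover $Z_J$ meets the diagonal of $\St$ in the smooth locus where $x_i=x_{i+1}$ for $i\in J$.

Work over the ring $O$ of Proposition \ref{prop-ring}, with a new homogeneous basis $z_b$ of generators of $\cI$. Let $z_1,\ldots,z_r$ restrict on $Z_J$ to equations of the $D_i$. After subtracting multiples of these, we may assume that the other $z_b$ vanish on $Z_J$. Write $W=\sum z_bw_b$, and let $K$ be the corresponding Koszul factorization.

The complex $\Hom_O(K,\Delta(\sigma_J))$ is the tensor product of the factorizations $(z_b\,|\,w_b)$ for $b\leq r$ and $(0\,|\,w_b)$ for $b>r$, taken over $Z_J$. The sequence $z_1,\ldots,z_r$ is regular on $Z_J$. So this complex maps quasi-isomorphically onto the Koszul complex of the $w_b$ with $b>r$, on the intersection of $Z_J$ with the diagonal. The resulting shift is $t^r$ together with the normal bundles of the $D_i$. These cancel $\cO(-\sum D_i)$, leaving $(q^{-1}t)^r$.

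On the intersection, the $w_b$ with $b>r$ are the components of $\omega$, viewed as a section of the subbundle of $\Omega$ which annihilates the tangent spaces of $Z_J$. The normal directions to the diagonal in $Z_J$ project onto the simple root directions in $\g/\fb$ indexed by $J$. So by \eqref{eq-omega} this subbundle is an extension of $\fb^\vee$ by $\fn_J$. Eliminating the regular section of $\fb^\vee$ leaves $\cA_{T,J}$.
\end{proof}

\subsection{Products of full twists}
We need a relative Hochschild--Kostant--Rosenberg theorem for factorizations; compare \cite{LP}. The resolution in its proof is adapted from \cite{AC}.

\begin{lemma}\label{lem-hkr}
On $\cZ$ we have $\delta^*\delta_*\cO\cong(\Lambda^\bullet\Omega,\ \omega\wedge-)$.
\end{lemma}
\begin{proof}
Use the second projection to write $\cO/\cI^2=\cO_\cZ\oplus\Omega$. On this ring $W$ equals $\omega$. Put $K_p=(\cO/\cI^2)\otimes_{\cO_\cZ}\Omega^{\otimes p}$. Moving the first tensor factor into $\cI/\cI^2$ defines a differential $d_0$, which makes $K_\bullet$ a resolution of $\cO_\cZ$. Let $h$ be the signed shuffle product with $\omega$. Then $h^2=0$ and $d_0h+hd_0=W$, so $(K_\bullet,d_0+h)$ is a factorization.

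Let $m$ be the rank of $\Omega$, and let $K'$ be the quotient of $K_\bullet$ by the subfactorization $d_0K_{m+1}\oplus\bigoplus_{p>m}K_p$. The kernel of $K'\to\delta_*\cO$ is bounded and $d_0$-exact. Its canonical truncations filter it by contractible factorizations, so $K'\cong\delta_*\cO$.

The rule $1\otimes\alpha_1\otimes\cdots\otimes\alpha_p\mapsto\frac1{p!}\alpha_1\wedge\cdots\wedge\alpha_p$ defines a map of factorizations $K'\to\delta_*(\Lambda^\bullet\Omega,\omega\wedge-)$. By adjunction we get a map $\delta^*\delta_*\cO\to(\Lambda^\bullet\Omega,\omega\wedge-)$. On $Y=0$ the potential vanishes, and comparison with a local Koszul resolution shows that this is the usual Hochschild--Kostant--Rosenberg isomorphism. The support of the cone is closed, stable under scaling $Y$, and disjoint from $Y=0$. So it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-twists}]
Put $\cE=\bigotimes_k(\det V_k)^{\otimes r_k}\otimes\Lambda$. By Theorem \ref{thm-embed}, the left side is $\Hom^*(\delta_*\cO,\delta_*\cE)$ on the stable locus. By adjunction and Lemma \ref{lem-hkr}, this is the cohomology of $\cE$ tensored with the Koszul complex of $\omega$. The claim follows from \eqref{eq-omega}.
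\end{proof}

\subsection{An obstruction to monoidality}
The following applies to the functor of \cite[Conjecture 1.1]{GNR}, restricted to perfect complexes. The fullness hypothesis is phrased so that several gradings on the source may be collapsed into one.

\begin{proposition}\label{prop-nomonoidal}
Let $\iota$ be an exact monoidal functor from a symmetric monoidal triangulated category to $\K^b(\SBim_n)$, compatible with grading shifts. Suppose that every morphism from $\iota E$ to a shift of $\iota E'$ is a sum of images of morphisms from $E$ to shifts of $E'$. Then $\FT_2$ is not in the essential image of $\iota$.
\end{proposition}
\begin{proof}
In the source, an endomorphism of the unit acts on any object in the same way from the left and from the right. By fullness, the left and right actions of $R$ on every $\iota E$ are homotopic. Fullness also shows that, up to shifts, the essential image is closed under taking the cone of a morphism which spans its homogeneous morphism space.

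Suppose that $\FT_2$ is in the image. Put $B=B_1$ and $z=x_2\otimes1-1\otimes x_2$, so that
\[
\FT_2\simeq\big(B(1)\xrightarrow{z}B(-1)\to R(-2)\big).
\]
The maps $R\to\FT_2$ of $t$-degree $2$ form a cyclic $R$-module, generated by the inclusion of the last term. So the image contains $K=(B(1)\xrightarrow{z}B(-1))$. The endomorphisms of $K$ of $t$-degree $1$ form the module $\End(B)/(z)\cong R$, generated by the identity of $B$. The cone of this generator is a shift of $B(3)\xrightarrow{z^2}B(-1)$. But $z$ acts nontrivially on its cohomology $B/z^2B$, a contradiction.
\end{proof}

\section{Vanishing results}\label{sec-vanishing}

In this section we prove Proposition \ref{prop-vanish}. For $\mu\in\Z^n$ put $\cL^\mu=\bigotimes_i\cL_i^{\mu_i}$. Call $\mu$ \emph{negligible} if it is nonzero and its last nonzero entry $\mu_j$ satisfies $-j<\mu_j<0$. A nonempty sum of distinct vectors $e_i-e_j$ with $i<j$ is negligible, as one sees by looking at the largest $j$ which occurs.

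\subsection{Line bundles on the free flag Hilbert scheme}
The projective tower in the next proof is taken from \cite{GNR,OR1}.

\begin{lemma}\label{lem-tower}
We have $R\Gamma(\cN,\cO)=R$, and $R\Gamma(\cN,\cL^\mu)=0$ for negligible $\mu$.
\end{lemma}
\begin{proof}
Write $\cN_k$ for the variety $\cN$ in rank $k$. On $\cN_{k-1}\times\Spec\C[x_k]$, the map
\[
(X-x_k,\ Y,\ v):\ V_{k-1}\oplus V_{k-1}\oplus\cO\to V_{k-1}
\]
is surjective by stability. Its kernel $\cE$ has rank $k$. An extension of $(X,Y,v)$ by a line $\cL_k$, on which $X=x_k$ and $Y=0$, is classified by a map $\cE\to\cL_k$. The extension is stable exactly when this map is nonzero. So $\cN_k$ is a $\mathbb{P}^{k-1}$-bundle over $\cN_{k-1}\times\Spec\C[x_k]$, with $\cL_k=\cO(1)$. Both claims follow by pushing forward along the tower.
\end{proof}

\subsection{Reduction to weights}
Fix the flag $F'$ with stabilizer $\Bor$. For $M\in\cH$, restrict $M$ to the fiber of $\St\to\Fl$ over $F'$ and push it forward to $\tg$. Call the result $\overline M$. Left convolution on $M$ corresponds to the integral transform on $\overline M$ with the same kernel. Let $\wt(M)$ be the set of torus weights of the derived fiber of $\overline M$ at $(0,F')$, tensored with $\det(\g/\fb)$. The weights of $\g/\fb$ are the $e_i-e_j$ with $i<j$.

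\begin{lemma}\label{lem-weights}
We have $\Hom^*(\one,\one)=R$, in $t$-degree $0$. If every element of $\wt(M)$ is negligible, then $\Hom^*(\one,M)=0$.
\end{lemma}
\begin{proof}
The coordinate $X'$ is linear and enters $W$ linearly. Let $\cX'$ be the variety of tuples $(X,F,F',Y,v)$ with $(X,F)\in\tg$ and $YF'^k\subset F'^{k+1}$ for all $k$. By Theorem \ref{thm-knorrer}(2), $\cC$ is equivalent to $\MF(\cX'^{\rm st},\Tr(XY))$. The right adjoint of $i_*p^*$ is $p_*i^!$, which differs from $p_*i^*$ by a line bundle and a shift. So $p_*i^*$ is an equivalence too.

This equivalence sends $M\in\cH$ to the factorization $M'$ obtained by pulling $M$ back along the coordinates $Y,v$ of $\cX'$. Let $j$ be the inclusion of the locus $F=F'$. Its stable part has quotient $\cN$, and $\one'=j_*\cO$. Therefore
\[
\Hom^*(\one,M)=H^\bullet(\cN,j^!M'),\qquad j^!=j^*\otimes\det(\g/\fb)[-\dim\Fl].
\]
The complex $j^!j_*\cO$ is filtered by the $\Lambda^p(\g/\fb)[-p]$, whose weights are negligible for $p>0$. With Lemma \ref{lem-tower} this proves the first claim.

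In general, $j^!M'$ is pulled back from $\fb\times\fn$. There it is represented by a $\Bor$-equivariant differential module $E$, free of finite rank over $\C[\fb\times\fn]$. The cohomology of its fiber at the origin has weights $\wt(M)$.

Define the height of $\mu$ to be $\sum_ii\mu_i$. The action of $\fn$ raises height, and multiplication by an off-diagonal coordinate lowers it. So the submodule of $E$ generated by the vectors of height at least $m$ is stable under $\Bor$ and under the differential. The subquotients of this finite filtration are sums of objects $E_\mu\otimes_R\cL^\mu$, where $E_\mu$ is a finite complex of graded free modules over $R=\C[x_1,\ldots,x_n]$. By the graded Nakayama lemma, $E_\mu$ is acyclic unless $\mu\in\wt(M)$. The second claim now follows from Lemma \ref{lem-tower}.
\end{proof}

\subsection{The weights of costandard objects}
The next lemma completes the proof of Proposition \ref{prop-vanish}.

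\begin{lemma}
If $w\neq1$, then every element of $\wt(\nabla_w)$ is negligible.
\end{lemma}
\begin{proof}
For $k\leq n$, let $i_k$ be the inclusion in $\tg$ of the locus where $F^m=F'^m$ for all $m\geq k$. Let $p_k$ be the smooth map from this locus to $\widetilde{\mathfrak{gl}}_k$ given by passing to $V/F'^k$. By base change, $i_{k*}p_k^*$ commutes with convolution by $\nabla_i$ for $i<k$. So for $u\in S_k$ we have
\begin{equation}\label{eq-induce}
\overline{\nabla_u}=i_{k*}p_k^*\big(\overline{\nabla_u^{(k)}}\big),
\end{equation}
where the superscript refers to $GL_k$. By the Koszul resolution for $i_k$, each element of $\wt(\nabla_u)$ is an element of $\wt(\nabla_u^{(k)})$ plus a sum of distinct vectors $e_i-e_j$ with $i<j$ and $j>k$. If that sum is nonempty, the result is negligible. By induction on $n$ we may therefore assume $w\notin S_{n-1}$.

Then $w=us_{n-1}u'$ with $u,u'\in S_{n-1}$ and lengths adding. Let $\gamma$ be the cocharacter which scales the last basis vector, and let $\ell=F'^{n-1}$ be the line this vector spans. Let $L\subset\tg$ be the component of the fixed locus of $\gamma$ on which $F^{n-1}=\ell$. Call a complex on $\tg$ \emph{good} if its derived restriction to $L$ has $\gamma$-weights in $[0,n-2]$. Since $(0,F')\in L$ and $\det(\g/\fb)$ has $\gamma$-weight $-(n-1)$, it suffices to show that $\overline{\nabla_w}$ is good.

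First consider $\nabla_{n-1}\overline{\nabla_{u'}}$. Apply \eqref{eq-induce} with $k=n-1$, and base change. We find that this complex is pushed forward from the smooth subvariety
\[
Z=\{(X,F)\in\tg:\ \ell\subset F^{n-2},\ (X-x_{n-1})\ell=0\}.
\]
On $Z$ it is pulled back along a $\gamma$-invariant map to $\widetilde{\mathfrak{gl}}_{n-1}$, so its fibers at fixed points have $\gamma$-weight $0$. The first condition defining $Z$ is the vanishing of a section of $\Hom(\ell,V/F^{n-2})$, and the second that of a section of $\Hom(\ell,F^{n-1})$. So at a point of $L\cap Z$, the conormal space of $Z$ has weight $1$ with multiplicity $n-2$ and weight $0$ with multiplicity $1$. The Koszul resolution shows that $\nabla_{n-1}\overline{\nabla_{u'}}$ is good.

Now let $i<n-1$. The equations of $L$ say that $F^{n-1}=\ell$ and that $X$ commutes with $\gamma$. They are pulled back from $\tg_i$, where they define a smooth subvariety $L_i$ of the same codimension. By base change, $\pi_i^*\pi_{i*}$ commutes with restriction to $L$. It preserves $\gamma$-weights there, since $\gamma$ acts trivially on $L$ and $L_i$. So convolution with $B_i$ preserves good complexes, and by \eqref{eq-ses} so does convolution with $\nabla_i$. Hence $\overline{\nabla_w}=\nabla_u\nabla_{n-1}\overline{\nabla_{u'}}$ is good.
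\end{proof}

\end{document}
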